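\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\GG}{\Gamma\backslash G}

\begin{document}

\title{Tight classes and the Gromov norm of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maximal representations are defined by equality in an estimate that holds for all bounded cohomology classes. We show that for a lattice in $PU(n,1)$, $n\geq2$, the K\"ahler class is, up to scaling, the only bounded class for which equality holds. Dually, we determine the homology classes on which the K\"ahler class attains the Gromov norm. It follows that the Gromov norm on the second homology of a closed complex hyperbolic surface is not polyhedral unless $b_2=1$.
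\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a lattice in $G=PU(n,1)$ and let $\kappa\in H^2_b(\Gamma,\R)$ be the bounded K\"ahler class, scaled to have norm one. Averaging over $\GG$ turns any class $b\in H^2_b(\Gamma,\R)$ into a multiple $t(b)\kappa$, and
\begin{equation}\label{mw}
|t(b)|\leq\|b\|.
\end{equation}
We call $b$ \emph{maximal} if $t(b)=\|b\|=1$. If the quotient $M=\Gamma\backslash\B$ of the complex hyperbolic ball is a closed manifold, then $t(b)=\langle b,P_M\rangle$, where
\begin{equation}\label{PM}
P_M=\frac{\kappa^{n-1}\cap[M]}{\langle\kappa^n,[M]\rangle}\in H_2(M,\R).
\end{equation}
There is then a dual inequality for classes $a\in H_2(M,\R)$,
\begin{equation}\label{dual}
\langle\kappa,a\rangle\leq\|a\|_1 .
\end{equation}
Here the \emph{Gromov norm} $\|a\|_1$ is the infimum of $\sum|a_i|$ over real singular cycles $\sum a_i\sigma_i$ representing $a$. We call $a$ \emph{tight} if equality holds in (\ref{dual}).

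The interest in these inequalities comes from representations in Hermitian Lie groups. Applied to the pullback of the K\"ahler class of such a group, (\ref{mw}) is the Milnor--Wood inequality of Burger and Iozzi \cite{BI07}, and equality defines the maximal representations. To study these, Burger, Iozzi and Wienhard introduced tight homomorphisms and tight maps \cite{BIW}. Hamlet \cite{H} showed that a tight map from an irreducible space other than the disc into a classical irreducible space is holomorphic or antiholomorphic. For $n\geq2$, maximal representations were shown to be rigid for targets of rank one in \cite{Co,BI08,KM08}, and for uniform lattices and classical targets by Koziarz and Maubon \cite{KM17}. Zariski dense representations were treated by Pozzetti \cite{P}, and targets of infinite dimension in \cite{DLP}.

Each of these results concerns the classes that come from one kind of target. The space $H^2_b(\Gamma,\R)$ is much larger. It contains the Euler classes of all actions on the circle and the classes of all quasimorphisms, and for uniform $\Gamma$ it is infinite dimensional by \cite{EF}. Our main theorem says that rigidity holds in the whole space.

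\begin{thm}\label{main}
Let $\Gamma$ be any lattice in $PU(n,1)$, $n\geq2$. Then $\kappa$ is the only maximal class in $H^2_b(\Gamma,\R)$.
\end{thm}

For $n=1$ the statement is immediate, since the cocycle representing $\kappa$ has absolute value one almost everywhere on the boundary. For $n\geq2$ it has absolute value one only on a null set.

We also determine the cases of equality in (\ref{dual}). By a \emph{complex geodesic submanifold} of $M$ we mean a holomorphic, isometric and totally geodesic immersion of a closed connected manifold $N$ of positive dimension. We allow $N=M$. Formula (\ref{PM}) for $N$ defines a class whose image in $H_2(M,\R)$ we denote by $P_N$.

\begin{thm}\label{face}
Let $M$ be a closed complex hyperbolic manifold of dimension $n\geq2$. The set of tight classes of norm one is the closed convex hull of the classes $P_N$ of the complex geodesic submanifolds of $M$.
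\end{thm}

This is a homological version of Toledo's theorem on maximal surface groups \cite{To}. Together the two theorems describe the Gromov norm to first order at $P_M$. We denote the dual norm on $H^2(M,\R)$ by $\|\cdot\|_\infty$.

\begin{thm}\label{round}
Let $M$ be a closed complex hyperbolic manifold of dimension $n\geq2$.
\begin{enumerate}
\item The Gromov norm on $H_2(M,\R)$ is differentiable at $P_M$. If its unit ball is a polytope, then the classes $P_N$ span $H_2(M,\R)$.
\item If $\eta$ is the real part of a nonzero holomorphic $2$-form, there is a constant $C$ such that
$$1<\|\kappa+s[\eta]\|_\infty\leq1+Cs^2\quad\text{for all real }s\neq0 .$$
In particular, the unit ball of the Gromov norm is not a polytope.
\item If $n=2$, the unit ball is a polytope if and only if $b_2(M)=1$.
\end{enumerate}
\end{thm}

Manifolds as in (2) exist in every dimension $n\geq2$ \cite{A}. By contrast, the Gromov norm on $H_2$ is polyhedral for closed oriented $3$-manifolds, by work of Thurston \cite{Th} and Gabai \cite{Ga}. It is also polyhedral for graphs of free groups with cyclic edge groups, by work of Calegari \cite{Ca}. We know of no earlier example of a word hyperbolic group for which it is not. We do not decide whether the norm takes irrational values on rational classes.

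Theorem \ref{main} also applies to actions on the circle. We denote by $e$ the real bounded Euler class of $\mathrm{Homeo}^+(S^1)$, which has norm $\frac12$.

\begin{cor}\label{circle}
Let $\Gamma$ be a lattice in $PU(n,1)$, $n\geq2$. Every homomorphism $\rho\colon\Gamma\to\mathrm{Homeo}^+(S^1)$ satisfies the strict Milnor--Wood inequality $|t(\rho^*e)|<\frac12$.
\end{cor}

\subsection{Outline of the paper and the proof}
In section 2 we fix notation and recall what is known about measures on $\GG$ that are invariant under the subgroup $L\simeq SU(1,1)$.

In section 3 we represent a maximal class $b$ by a cocycle on the boundary sphere. We show that $b-\kappa$ vanishes to second order, in an $L^1$ sense, at triples that lie on a chain.

Section 4 contains the main idea. We write $b-\kappa$ as the coboundary of a bounded function $\varphi(x,y)$ and differentiate $\varphi$ once in each variable. This gives a closed $2$-form with distribution coefficients. The vanishing to second order forces the coefficients to be finite $L$-invariant measures on $\GG$. By Ratner's theorem they are multiples of the Haar measure, apart from terms carried by submanifolds of codimension at least four. A closed $2$-form cannot have such terms. Hence the form is $G$-invariant, and this will imply that $b=\kappa$.

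In section 5 we study the integrals of closed forms over triangles of nearly maximal area. In section 6 we prove the results above. Two elementary lemmas on distributions are proved in the Appendix.

The idea of restricting a measurable cocycle to chains is due to Burger and Iozzi \cite{BI08}. Ratner's theory was applied to maximal representations, in a different way, in \cite{KM17}. The duality argument in section 5 is that of Sullivan \cite{Su}.

\section{Preliminaries}
We denote by $\B$ the unit ball of $\C^n$, by $S$ its boundary and by $S^{(2)}$ the set of pairs of distinct points of $S$. The invariant metric has holomorphic sectional curvature $-1$ and K\"ahler form $\omega$. Its sectional curvatures lie in $[-1,-\frac14]$.

A \emph{complex subspace} is a nonempty intersection of $\B$ with a complex affine subspace. If it has dimension one it is a \emph{complex geodesic}, and its boundary is a \emph{chain}. Every complete connected totally geodesic submanifold of $\B$ is either a complex subspace or totally real. We refer to \cite{Go} for these facts and the next ones.

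For $x,y,z\in\overline\B$, no two of which are the same point of $S$, put
\begin{equation}\label{cartan}
c(x,y,z)=\frac2\pi\Big(\arg(1-\langle x,y\rangle)+\arg(1-\langle y,z\rangle)+\arg(1-\langle z,x\rangle)\Big),
\end{equation}
with arguments in $(-\frac\pi2,\frac\pi2)$. The function $c$ is a continuous, alternating and $G$-invariant cocycle. For points of $\B$, the integral of $\omega$ over a triangle $\Delta(x,y,z)$ with geodesic sides is $\pi c(x,y,z)$. On triples of distinct points of $S$ the function $c$ is real analytic, and it is a multiple of Cartan's angular invariant. We have $|c|\leq1$, and $c=1$ exactly at the positively oriented triples on a chain.

Let $D$ be the complex geodesic $\B\cap(\C\times\{0\})$, and let $L\subset G$ be the image of the standard subgroup $SU(1,1)\subset SU(n,1)$ preserving $D$. Its Lie algebra is $\mathfrak l\subset\mathfrak g$.

\begin{lma}\label{subgroups}
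Let $H\subset G$ be a closed connected subgroup containing $L$. There is a smallest $H$-invariant complex subspace $Y$. It contains $D$, and $H$ induces the full group of holomorphic automorphisms of $Y$. In particular, $Y=\B$ only if $H=G$.
\end{lma}
\begin{proof}
Every point of $\partial D$ is the attracting fixed point of a loxodromic element of $L$. Hence $L$ fixes no point of $\overline\B$, and the boundary of an $L$-invariant totally geodesic submanifold contains $\partial D$. Such a submanifold cannot be totally real, so it is a complex subspace containing $D$.

Let $Y$ be the intersection of the $H$-invariant complex subspaces. The image of $H$ in $\mathrm{Aut}(Y)$ is connected, fixes no point of $\overline Y$ and preserves no proper totally geodesic submanifold of $Y$. By \cite[\S4.4]{CG} a Lie subgroup with these properties is all of $\mathrm{Aut}(Y)$.
\end{proof}

Since $L$ is generated by unipotent one-parameter subgroups, Ratner's theorems \cite{Ra} give the following.

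\begin{thm}\label{ratner}
Let $m$ be an ergodic $L$-invariant probability measure on $\GG$. There are a closed connected subgroup $H\supset L$ and an element $g\in G$ such that $m$ is the $H$-invariant probability measure on the closed orbit $\Gamma gH$. For a given lattice $\Gamma$, only countably many groups $gHg^{-1}$ occur.
\end{thm}

\section{Continuous bounded cohomology}
We first recall the description of $H^2_b(\Gamma,\R)$ on the boundary; see \cite{BM,Mo}. The space $H^2_b(\Gamma,\R)$ is isometrically isomorphic to the space of $\Gamma$-invariant alternating cocycles in $L^\infty(S^3)$, where $S^3=S\times S\times S$. We use the same letter for a class and its cocycle. The class $\kappa$ corresponds to $c$, and the $G$-invariant cocycles are the multiples of $c$.

With $dg$ the invariant probability measure on $\GG$, the number $t(b)$ is defined by
\begin{equation}\label{transfer}
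\int_{\GG}b(gx,gy,gz)\,dg=t(b)\,c(x,y,z)\quad\text{almost everywhere}.
\end{equation}
This gives (\ref{mw}). The average (\ref{transfer}) commutes with the map to ordinary cohomology, where it becomes the average of a differential form. For a closed manifold $M$ this gives $t(b)=\langle b,P_M\rangle$; see \cite{BI07}. These facts hold for $n=1$ as well.

For a closed $M$ the space $H^2_b(\Gamma,\R)$ is also the bounded singular cohomology of $M$, and the image of $\kappa$ in $H^2(M,\R)$ is $[\omega]/\pi$. Every class in $H^2(M,\R)$ is bounded, since geodesic triangles can be filled with bounded area. Hence $\|\cdot\|_1$ is a norm. By the Hahn--Banach theorem, every $\beta\in H^2(M,\R)$ is the image of a bounded class of norm exactly $\|\beta\|_\infty$.

For the rest of this section and in the next one, $b$ is a maximal class and $n\geq2$. We put $u=b-c$ and
$$\varphi(x,y)=\int_Su(x,y,z)\,dz,$$
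where $dz$ is the round probability measure. The function $\varphi$ is bounded and antisymmetric, but need not be $\Gamma$-invariant. The cocycle identity gives
\begin{equation}\label{cob}
u(x,y,z)=\varphi(x,y)+\varphi(y,z)+\varphi(z,x)\quad\text{almost everywhere}.
\end{equation}

We need to evaluate $u$ at triples on a chain, which form a null set. For $(x,y)\in S^{(2)}$ the map $g\mapsto(gx,gy)$ is a submersion from $G$ onto $S^{(2)}$. Hence
$$\varphi_{x,y}(g):=\varphi(gx,gy)$$
is a well defined element of $L^\infty(G)$ for \emph{every} such pair. Near a given pair $(x_0,y_0)$ we can choose a smooth map $h$ with values in $G$ such that $h(x,y)$ sends $(x_0,y_0)$ to $(x,y)$. Then
\begin{equation}\label{transl}
\varphi_{x,y}(g)=\varphi_{x_0,y_0}(g\,h(x,y)).
\end{equation}
Thus $\varphi_{x,y}$ depends continuously on $(x,y)$ in $L^1_{loc}(G)$, and its pairing with a test function depends smoothly on $(x,y)$. For distinct points $x,y,z\in S$ we define
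$$u_{x,y,z}=\varphi_{x,y}+\varphi_{y,z}+\varphi_{z,x}\in L^\infty(G).$$

\begin{lma}\label{defect}
For every triple of distinct points of $S$, the function $u_{x,y,z}$ is left $\Gamma$-invariant and
$$\|u_{x,y,z}\|_{L^1(\GG)}\leq2\big(1-c(x,y,z)\big).$$
\end{lma}
\begin{proof}
By (\ref{cob}) and Fubini's theorem, for almost every triple we have $u_{x,y,z}(g)=u(gx,gy,gz)$ for almost every $g$. Since $\|b\|=t(b)=1$, for almost every triple the function $u_{x,y,z}$ is $\Gamma$-invariant and satisfies
$$u_{x,y,z}\leq1-c(x,y,z),\qquad\int_{\GG}u_{x,y,z}\,dg=0 .$$
The functions $u_{x,y,z}$ are uniformly bounded and depend continuously on the triple in $L^1_{loc}(G)$. As $c$ is continuous and $\GG$ has finite volume, these three properties hold for all triples of distinct points. The $L^1$ norm of a function of mean zero is twice the integral of its positive part, which gives the estimate.
\end{proof}

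\section{The mixed differential of a maximal class}
Write the exterior derivative on $S\times S$ as $d=d_1+d_2$, according to the two factors. We consider the $2$-form with distribution coefficients
$$\Xi=d_1d_2\varphi=d(d_2\varphi)$$
on $S^{(2)}$. It is closed. Our aim is to show that it is $G$-invariant.

Fix a positively oriented triple $x_0,y_0,z_0$ on $\partial D$. Let $\Pi\colon G\to S^{(2)}$ be the submersion $g\mapsto(gx_0,gy_0)$ and put $\xi=\Pi^*\Xi$. We regard elements of $\mathfrak g$ as left invariant vector fields. The \emph{coefficients} of $\xi$ are the distributions $\xi(X,Y)$ on $G$, for $X,Y\in\mathfrak g$.

Let $\mathfrak p_x$ and $\mathfrak p_y$ be the Lie algebras of the stabilizers of $x_0$ and $y_0$. Since $G$ is transitive on $S^{(2)}$, and $L$ is transitive on pairs of distinct points of $\partial D$, we have
\begin{equation}\label{sum}
\mathfrak g=\mathfrak p_x+\mathfrak p_y,\qquad\mathfrak l=(\mathfrak l\cap\mathfrak p_x)+(\mathfrak l\cap\mathfrak p_y).
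\end{equation}

\begin{lma}\label{measure}
Every coefficient of $\xi$ is left $\Gamma$-invariant and defines a finite signed measure on $\GG$. Further, $\xi(X,Z)=0$ for all $X\in\mathfrak g$ and $Z\in\mathfrak l$.
\end{lma}
\begin{proof}
The map $\Pi$ sends fields in $\mathfrak p_y$ to vectors tangent to the first factor, and fields in $\mathfrak p_x$ to vectors tangent to the second. Hence $\xi$ vanishes on $\mathfrak p_x\times\mathfrak p_x$ and on $\mathfrak p_y\times\mathfrak p_y$. By (\ref{sum}) it suffices to consider $\xi(X,Y)$ for $X\in\mathfrak p_y$ and $Y\in\mathfrak p_x$.

Put $x_s=\exp(sX)x_0$ and $y_t=\exp(tY)y_0$. We have
$$\xi(X,Y)=\frac{\partial^2}{\partial s\,\partial t}\Big|_{s=t=0}\varphi_{x_s,y_t}$$
in the sense of distributions. For smooth $\varphi$ this is the definition of $d_1d_2\varphi$. The general case follows by approximating $\varphi$ in $L^1$, since by (\ref{transl}) the derivatives can be moved to the test function. Therefore $\xi(X,Y)$ is the limit of $R(s,t)/st$ as $(s,t)\to0$, where
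$$R(s,t)=\varphi_{x_s,y_t}-\varphi_{x_s,y_0}-\varphi_{x_0,y_t}+\varphi_{x_0,y_0}.$$
We also have
$$R(s,t)=u_{x_s,y_t,z_0}-u_{x_s,y_0,z_0}-u_{x_0,y_t,z_0}+u_{x_0,y_0,z_0},$$
because the terms involving $z_0$ cancel. In particular $R(s,t)$ is $\Gamma$-invariant.

The function $1-c(x_s,y_t,z_0)$ is smooth and nonnegative near the origin, and vanishes there. It is thus $O(s^2+t^2)$. By Lemma \ref{defect}, the functions $R(s,s)/s^2$ are bounded in $L^1(\GG)$. Their limit is therefore a finite signed measure on $\GG$.

Suppose now that $Y\in\mathfrak l$. Then $x_0,y_t,z_0$ is a positively oriented triple on $\partial D$ for small $t$. So $1-c(x_s,y_t,z_0)$ vanishes on the whole line $s=0$, and is $O(s^2)$ uniformly in $t$. Hence $\|R(s,t)\|_{L^1(\GG)}=O(s^2)$. Taking $t=\sqrt s$ we get $\xi(X,Y)=0$. The case $X\in\mathfrak l$ is symmetric, and the last assertion follows from (\ref{sum}).
\end{proof}

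\begin{lma}\label{invariant}
Every coefficient of $\xi$ is invariant under right translation by $L$.
\end{lma}
\begin{proof}
For $Z\in\mathfrak l$ we have $\iota_Z\xi=0$ and $d\xi=0$, so the Lie derivative of $\xi$ along $Z$ vanishes. The flow of $Z$ consists of right translations. As $L$ is connected, the form $\xi$ is invariant under right translation by $L$.

It follows that the coefficients span a finite dimensional representation of $L$, which is a quotient of $\Lambda^2\mathfrak g$. Translation preserves the total variation of a measure on $\GG$, so this representation is bounded. A bounded finite dimensional representation of $SU(1,1)$ is trivial.
\end{proof}

We need two facts about distributions, whose proofs are in the Appendix. The first is a special case of a theorem on flat chains \cite[4.1.21]{Fe}.

\begin{lma}\label{support}
If the coefficients of a closed $2$-form on a manifold are Radon measures, then their restrictions to any submanifold of codimension at least three vanish.
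\end{lma}

\begin{lma}\label{diagonal}
Let $n\geq2$ and let $F\in L^\infty(S\times S)$ be antisymmetric. If $d_1d_2F=0$ on $S^{(2)}$, then $F(x,y)=f(x)-f(y)$ almost everywhere for some function $f$.
\end{lma}

\begin{thm}\label{Ginv}
The form $\Xi$ is $G$-invariant.
\end{thm}
\begin{proof}
Let $m$ be a coefficient of $\xi$. Its positive and negative parts are finite $L$-invariant measures on $\GG$. We decompose them into ergodic components and apply Theorem \ref{ratner}.

Consider a component on an orbit $\Gamma gH$ with $H\neq G$, and let $Y\neq\B$ be given by Lemma \ref{subgroups}. For $h\in H$ the points $ghx_0$ and $ghy_0$ lie in $\partial(gY)$. The subspace $gY$ is determined by the group $gHg^{-1}$, so only countably many such subspaces occur. Let $\mathcal Y$ be the countable set of their $\Gamma$-translates, and put
$$E=\bigcup_{Y'\in\mathcal Y}\Pi^{-1}(\partial Y'\times\partial Y').$$
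As a measure on $G$, $m$ is then the sum of a multiple of the Haar measure and a measure carried by $E$.

Each $\partial Y'$ has real codimension at least two in $S$. Hence $E$ is a countable union of submanifolds of codimension at least four. It has Haar measure zero, and $m|_E=0$ by Lemma \ref{support}. So $m$ is a multiple of the Haar measure.

Thus $\xi$ has constant coefficients in a left invariant frame. Since $\Pi$ is an equivariant surjective submersion, $\Xi$ is $G$-invariant.
\end{proof}

\section{Triangles of nearly maximal area}
In this section $M=\Gamma\backslash\B$ is a closed manifold. We identify forms on $M$ with their lifts to $\B$.

\subsection{Closed forms}
The lifts of the complex geodesics foliate the projectivized complex tangent bundle $\mathbb PM$. Forms on $M$ pull back to $\mathbb PM$, and $\omega$ gives the area form of each leaf. Every geodesic of $\B$ lies in a unique complex geodesic, so it lifts to a leaf.

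Given a closed $2$-form $\eta$ on $M$ and a smooth $1$-form $\theta$ on $\mathbb PM$, we can thus define
$$\beta(p,q,r)=\int_{\Delta(p,q,r)}\eta-\int_{\partial\Delta(p,q,r)}\theta\qquad(p,q,r\in\B).$$
This is an alternating $\Gamma$-invariant cocycle. It represents $[\eta]$, because the second term is the coboundary of an invariant cochain.

\begin{lma}\label{limit}
The cocycle $\beta$ is bounded. Suppose that $\varepsilon>0$ and that $\eta-d\theta\leq\varepsilon\omega$ on every leaf. Then there is a $\delta>0$ such that $\beta\leq2\pi\varepsilon$ on all triples with $c\geq1-\delta$.
\end{lma}
\begin{proof}
We write $C$ for constants that do not depend on the triangle or on the number $T$ below. Every triangle has a centre $o$ within distance $C$ of its three sides.

Let $p$ be a vertex, and follow the two sides issuing from $p$ at unit speed. As the curvature is at most $-\frac14$, their velocity vectors at time $d(p,o)-\tau$ are within distance $Ce^{-\tau/2}$ of each other, for $C\leq\tau\leq d(p,o)$. Fix a large $T$. If $d(p,o)>T$, we cut off the corner at $p$ along the geodesic segment joining the points of the two sides at distance $d(p,o)-T$ from $p$. This segment has length at most $Ce^{-T/2}$, and the corner can be filled with area at most $Ce^{-T/2}$.

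The form $\theta$ defines a Lipschitz function on the unit tangent bundle of $M$ which is odd under $v\mapsto-v$. The boundary of the triangle runs through the two sides in opposite directions. Their contributions to $\int\theta$ in the corner therefore cancel up to $Ce^{-T/2}$. What is left of the triangle is a polygon with at most six sides, contained in the ball of radius $T+C$ about $o$. This shows that $\beta$ is bounded.

Now take a sequence of triangles with $c\to1$. After translating by $\Gamma$ and passing to a subsequence, we may assume that the centres converge in $\B$ and that the vertices converge in $\overline\B$. No two vertices tend to the same point of $S$, since the sides stay close to the centres. Hence $c=1$ at the limit, which is a positively oriented ideal triangle in a complex geodesic.

Along a further subsequence the truncated triangles converge to a hexagon $Q$ inside this ideal triangle. Three sides of $Q$ have length at most $Ce^{-T/2}$. By Stokes' theorem in the leaf,
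$$\limsup\beta\leq\int_Q(\eta-d\theta)+Ce^{-T/2}\leq\pi\varepsilon+Ce^{-T/2}.$$
For large $T$ this is less than $2\pi\varepsilon$, which proves the lemma.
\end{proof}

\begin{lma}\label{hb}
Suppose that $\langle[\eta],P_N\rangle\leq0$ for every complex geodesic submanifold $N$. Then for every $\varepsilon>0$ there is a $\theta$ such that $\eta-d\theta\leq\varepsilon\omega$ on every leaf.
\end{lma}
\begin{proof}
For a $2$-form $\sigma$ on $\mathbb PM$, let $\sigma/\omega$ be its ratio to $\omega$ along the leaves. Suppose that no such $\theta$ exists. By the Hahn--Banach theorem there is a probability measure $\mu$ on $\mathbb PM$ with
$$\int(d\theta/\omega)\,d\mu=0\text{ for all }\theta,\qquad\int(\eta/\omega)\,d\mu\geq\varepsilon .$$
The first condition says that $\mu$ is locally the product of the area on the leaves and an invariant transverse measure \cite{Su}. We have $\mathbb PM=\GG/K_0$, where $K_0$ is the compact group preserving $D$ and the origin, and the leaves are the images of the $L$-orbits. The $K_0$-invariant lift of $\mu$ to $\GG$ is therefore $L$-invariant.

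Consider an ergodic component of this lift, with $g$, $H$ and $Y$ as in Theorem \ref{ratner} and Lemma \ref{subgroups}. The orbit $\Gamma gH$ is compact, so $N=(\Gamma\cap gHg^{-1})\backslash gY$ is a complex geodesic submanifold. Let $k$ be its dimension. Since $H$ induces all of $\mathrm{Aut}(Y)$, the component projects to the image of the homogeneous probability measure on $\mathbb PN$. The integral of $\eta/\omega$ against this measure is
$$\frac{\int_N\eta\wedge\omega^{k-1}}{\int_N\omega^k}=\frac1\pi\langle[\eta],P_N\rangle\leq0 .$$
Hence $\int(\eta/\omega)\,d\mu\leq0$, a contradiction.
\end{proof}

\subsection{Holomorphic forms}
For holomorphic forms we have an explicit estimate.

\begin{lma}\label{holo}
Let $\alpha$ be a holomorphic $2$-form on $M$. There is a constant $C$ such that, for all $p,q,r\in\B$,
$$\Big|\int_{\Delta(p,q,r)}\alpha\Big|\leq C\big(1-|c(p,q,r)|\big)^{1/2}.$$
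\end{lma}
\begin{proof}
The form $\alpha$ is closed, and we will otherwise use only that it is of type $(2,0)$ and bounded. So we may assume that $p=0$ and $q\neq r$.

At a point $z\in\B$, the vector $z$ has length $2|z|/(1-|z|^2)$. A vector $v$ that is complex orthogonal to $z$ has length $2|v|/(1-|z|^2)^{1/2}$. Since $\alpha$ is complex bilinear and alternating, there is a constant $K$, depending only on its supremum norm, such that
$$|\alpha_z(z,v)|\leq K\,|z\wedge v|\,(1-|z|^2)^{-3/2}\qquad(v\in\C^n).$$

Write the complex geodesic through $q$ and $r$ as $w=a+R\zeta e$, $|\zeta|<1$, where $|e|=1$, $a\perp e$ and $R^2=1-|a|^2$. The side $[q,r]$ corresponds to a geodesic segment $I=[\zeta_q,\zeta_r]$ in the Poincar\'e disc. We fill the triangle by the points $\lambda w$, with $0\leq\lambda\leq1$ and $w\in[q,r]$. We have
$$|w\wedge dw|=|a|R\,|d\zeta|,\qquad 1-|w|^2=R^2(1-|\zeta|^2),$$
and $\int_0^1\lambda(1-\lambda^2|w|^2)^{-3/2}d\lambda\leq(1-|w|^2)^{-1/2}$. Hence
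$$\Big|\int_{\Delta(p,q,r)}\alpha\Big|\leq K\int_I\frac{|d\zeta|}{(1-|\zeta|^2)^{1/2}}=\frac K2\int_I\frac{d\tau}{\cosh(\varrho/2)},$$
where $\tau$ is hyperbolic arclength and $\varrho=d(0,\zeta)$.

Let $\zeta_0$ be the point of $I$ closest to $0$, at distance $\varrho_0$, and measure $\tau$ from $\zeta_0$. Then $\cosh\varrho\geq\cosh\varrho_0\cosh\tau$, so $1/\cosh(\varrho/2)\leq4e^{-(\varrho_0+|\tau|)/2}$. The right hand side above is thus at most $8Ke^{-\varrho_0/2}$.

Finally, $1-\langle q,r\rangle=R^2(1-\zeta_q\overline{\zeta_r})$. By (\ref{cartan}), the triangle with vertices $0,\zeta_q,\zeta_r$ in the disc has area $\pi|c|$, where $c=c(p,q,r)$. If $\zeta_0$ is an endpoint of $I$, the angle there is at least $\pi/2$, and $|c|\leq\frac12$. Otherwise the triangle is the union of two right triangles with a common leg of length $\varrho_0$. Each has area at most $\frac\pi2-2\arctan e^{-\varrho_0}$, so
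$$\pi(1-|c|)\geq4\arctan e^{-\varrho_0}\geq\pi e^{-\varrho_0}.$$
In both cases $e^{-\varrho_0}\leq2(1-|c|)$, and the lemma follows.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b$ be maximal, and let $u$ and $\varphi$ be as in section 3. For $g\in G$ put $F(x,y)=\varphi(gx,gy)-\varphi(x,y)$. By Theorem \ref{Ginv} we have $d_1d_2F=0$ on $S^{(2)}$. By Lemma \ref{diagonal},
$$F(x,y)+F(y,z)+F(z,x)=0\quad\text{almost everywhere}.$$
In view of (\ref{cob}), this says that $u$ is invariant under $g$. So $u$ is $G$-invariant and hence a multiple of $c$. Since $t(u)=t(b)-1=0$, we get $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{face}]
The tight classes of norm one form the closed convex set
$$\mathcal F=\{a:\|a\|_1\leq1,\ \langle\kappa,a\rangle=1\}.$$
We have $\langle\kappa,P_N\rangle=1$. Inequality (\ref{mw}) for $\pi_1(N)$ gives $|\langle b,P_N\rangle|\leq\|b\|$ for all $b\in H^2_b(\Gamma,\R)$. Hence $P_N\in\mathcal F$.

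Suppose that some $a\in\mathcal F$ is not in the closed convex hull of the $P_N$. We separate $a$ from this hull by a cohomology class and subtract a multiple of $\kappa$. This gives a closed form $\eta$ with
$$\langle[\eta],a\rangle>0,\qquad\langle[\eta],P_N\rangle\leq0\text{ for all }N.$$
Given $\varepsilon>0$, choose $\theta$ as in Lemma \ref{hb}, and $\beta$ and $\delta$ as in Lemma \ref{limit}. Let $s>0$ satisfy $s\sup|\beta|\leq\delta$. Then $c+s\beta\leq1+2\pi\varepsilon s$ on the triples with $c\geq1-\delta$, and $c+s\beta\leq1$ on the others. As $c+s\beta$ is alternating, its supremum norm is at most $1+2\pi\varepsilon s$. Pairing with $a$ gives
$$1+s\langle[\eta],a\rangle\leq1+2\pi\varepsilon s .$$
For small $\varepsilon$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{round}]
(1) We have $\|P_M\|_1=1$. Let $\beta\in H^2(M,\R)$ be a supporting functional at $P_M$, so that $\|\beta\|_\infty=\langle\beta,P_M\rangle=1$. It is the image of a bounded class of norm one, and this class is maximal. By Theorem \ref{main}, $\beta=\kappa$. A norm on a finite dimensional space is differentiable at every point where the supporting functional is unique.

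If the unit ball is a polytope, then $P_M$ lies on a facet, and this facet must be $\mathcal F$. A facet spans $H_2(M,\R)$, so the $P_N$ do as well by Theorem \ref{face}.

(2) Since $\eta\wedge\omega^{n-1}=0$, we have $\langle\kappa+s[\eta],P_M\rangle=1$ and hence $\|\kappa+s[\eta]\|_\infty\geq1$. Equality would make $\kappa+s[\eta]$ a supporting functional at $P_M$, so that $s[\eta]=0$ by the proof of (1). But $[\eta]\neq0$ by the Hodge decomposition. This proves the lower bound.

The class $\kappa+s[\eta]$ is represented by the cocycle $c+s\int_\Delta\eta$. By Lemma \ref{holo}, with $x=1-|c|$, its absolute value is at most
$$1-x+C|s|\sqrt x\leq1+C^2s^2/4 .$$
This proves the upper bound. If the unit ball were a polytope, the function $s\mapsto\|\kappa+s[\eta]\|_\infty$ would be piecewise linear. The two bounds rule this out.

(3) If $b_2(M)=1$ the unit ball is an interval. Conversely, suppose that it is a polytope. By (2) we have $h^{2,0}=0$. A complex hyperbolic surface satisfies $c_1^2=3c_2>0$, so Noether's formula gives $1-h^{1,0}=c_2/3>0$. Hence $h^{1,0}=0$ and $c_2=3$, which means that $b_2(M)=1$.
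\end{proof}

\begin{proof}[Proof of Corollary \ref{circle}]
If $|t(\rho^*e)|=\frac12$, then $2\rho^*e=\pm\kappa$ by Theorem \ref{main}. On the other hand, by \cite{Bu} a nonzero class $\rho^*e$ is represented on $S^3$ by a constant multiple of $\mathrm{or}(f(x),f(y),f(z))$. Here $\mathrm{or}$ is the orientation cocycle of the circle, and $f\colon S\to S^1$ is a measurable boundary map for the minimal strongly proximal action associated to $\rho$. So $c$ would take only finitely many values outside a null set. This is false for $n\geq2$, since $c$ is continuous on triples of distinct points and takes every value in $[-1,1]$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{support}]
Choose local coordinates $s_1,s_2,\dots$ in which the submanifold is $V=\{s'=0\}$, where $s'=(s_1,\dots,s_m)$ and $m\geq3$. Let $\xi_{ij}$ be the coefficients of the form. Given $i\neq j$, choose $k\leq m$ different from both. Since the form is closed,
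$$\partial_k\xi_{ij}+\partial_i\xi_{jk}+\partial_j\xi_{ki}=0 .$$
We pair this identity with $\psi_\delta=\psi\,s_k\,\chi(s'/\delta)$, where $\psi$ is a test function and $\chi\in C_c^\infty(\R^m)$ equals one near the origin.

The first derivatives of $\psi_\delta$ are bounded uniformly in $\delta\leq1$. As $\delta\to0$, the function $\partial_k\psi_\delta$ tends pointwise to $\psi\,1_V$, while $\partial_i\psi_\delta$ and $\partial_j\psi_\delta$ tend pointwise to zero. By dominated convergence $\int_V\psi\,d\xi_{ij}=0$. As $\psi$ is arbitrary, $\xi_{ij}|_V=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diagonal}]
Let $V$ and $W$ be smooth vector fields on $S$. By assumption,
$$\iint F\,\mathrm{div}_1\mathrm{div}_2\big(\chi(x,y)\,V(x)\otimes W(y)\big)\,dx\,dy=0$$
for every smooth function $\chi$ that vanishes near the diagonal. We choose $\chi$ equal to one outside the $\delta$-neighbourhood of the diagonal, with derivatives of order $j\leq2$ of size $O(\delta^{-j})$. This neighbourhood has volume $O(\delta^{2n-1})$ and $F$ is bounded. Replacing $\chi$ by $1$ thus changes the integral by $O(\delta^{2n-3})$. Since $n\geq2$, letting $\delta\to0$ gives
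$$\iint F(x,y)\,\mathrm{div}V(x)\,\mathrm{div}W(y)\,dx\,dy=0 .$$
Every smooth function of mean zero on $S$ is a divergence. It follows that $F(x,y)=f_1(x)+f_2(y)$ almost everywhere. As $F$ is antisymmetric, we can take $f=(f_1-f_2)/2$.
\end{proof}

\end{document}
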